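\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.5cm,right=2.5cm]{geometry}
\usepackage{tikz}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defn}[1]{\emph{\color{blue}#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\conv}{\operatorname{conv}}

\title{Many ellipsoids and many polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Padrol, Philippe and Santos proved that, in each fixed dimension $d>3$, polytopes with $n$ labeled vertices have at least $(n!)^{d-2-o(1)}$ combinatorial types. We give a short elementary proof, by cutting disjoint caps off a single product of polygons. For even $d$ it gives the larger exponent $d-1$. One further lemma raises the exponent to $d^2/2-O(d)$, which has the same order of growth as the exponent $d^2$ in the upper bound.
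\end{abstract}

\maketitle

\section{Introduction}

The \defn{combinatorial type} of a convex polytope records which sets of vertices span faces. How many types of $d$-polytopes with $n$ labeled vertices are there? For $d=3$, Steinitz's Theorem turns this into a question about planar graphs, and precise asymptotics are known~\cite{BW88}. For fixed $d>3$ the answer lies between two powers of $n!$, and the problem is to find the right exponent.

The upper bound $(n!)^{d^2+o(1)}$ comes from work of Goodman and Pollack~\cite{GP86} and Alon~\cite{Alon86}. On the other side, Shemer~\cite{Shemer82} gave a superexponential family of polytopes, and Padrol~\cite{Pad13} reached $(n!)^{\floor{d/2}-o(1)}$. The best lower bound that we know of is $(n!)^{d-2-o(1)}$, due to Padrol, Philippe and Santos~\cite[Theorem~1.1]{PPS}. Their proof builds Padrol's neighborly polytopes by iterated lexicographic liftings. It then shows that suitable realizations of them have many regular triangulations, by following a sequence of flips whose length is estimated with $h$-vectors.

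Our main purpose is to give a simpler proof of their theorem. We obtain it in the following form, where the exponent $2\floor{d/2}-1$ equals $d-2$ for odd $d$ and $d-1$ for even $d$.

\begin{theorem}\label{thm:many}
Fix $d>3$. As $n\to\infty$, simplicial $d$-polytopes with $n$ vertices have at least
\[
(n!)^{2\floor{d/2}-1-o(1)}\ \ge\ (n!)^{d-2-o(1)}
\]
labeled combinatorial types.
\end{theorem}

The idea is as follows. By polarity we may count polytopes with $n$ facets. The vertices of a product of $k$ polygons form a $k$-dimensional grid. If the polygons are inscribed in a parabola, then the grid points in an axis-parallel ellipsoid can be cut off by one hyperplane, and disjoint ellipsoids give disjoint cuts. We spend $o(n)$ facets on the polygons and all the others on such cuts. Each cut has $2k$ parameters, given by the center and the semi-axes of its ellipsoid, and all of them can be read from the combinatorial type. Sections~\ref{sec:patterns} and~\ref{sec:polytopes} contain the whole proof, which uses only the most basic facts about polytopes.

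\medskip

The combinatorial type remembers more than centers and semi-axes: it remembers exactly which grid points each cut removes. Exploiting this in Section~\ref{sec:more} gives a second result, which is not needed for the first.

\begin{theorem}\label{thm:more}
Fix $d>3$ and let $k=\floor{d/2}$. As $n\to\infty$, simplicial $d$-polytopes with $n$ vertices have at least
\[
(n!)^{2k(k-1)+1-o(1)}
\]
labeled combinatorial types.
\end{theorem}

To our knowledge, this is the first lower bound whose exponent is quadratic in $d$. The ratio between the exponents in the upper and lower bounds now tends to $2$ as $d$ grows.

The closest earlier construction is one of Nevo, Santos and Wilson~\cite[Section~4.2]{NSW16}. They view the join of two paths as a grid, divide it into subgrids, and replace a diamond-shaped region of each subgrid using one new vertex. In this way they obtain $4$-polytopes with many non-simplicial facets, and many geodesic spheres. Our layout is essentially polar to theirs. What we add is that the regions can be arbitrary axis-parallel ellipsoids, chosen independently, and that convexity then follows from a single inequality. We also borrow two standard devices. One is the linearization of quadrics by a lifting map; see~\cite{Mat02}. The other is to fix a frame of $o(n)$ objects and let each remaining object choose its position relative to the frame, as is done for other counting problems in~\cite{Sau21,ACGG26}.

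\section{Definitions and notation}

Our terminology for polytopes is that of~\cite{Zie95}. We write $[n]=\{1,\dots,n\}$. Two polytopes with vertices labeled by $[n]$ have the same \defn{labeled combinatorial type} if the same subsets of $[n]$ are vertex sets of faces in both. Let \defn{$p(d,n)$} be the number of labeled combinatorial types of simplicial $d$-polytopes with $n$ vertices.

A $d$-polytope is \defn{simple} if each vertex lies in exactly $d$ facets. If its facets are labeled by $[n]$, its \defn{nerve} is the family of subsets of $[n]$ whose facets have a common point. The nerve of a simple polytope is the boundary complex of its polar, which is a simplicial polytope. Hence $p(d,n)$ is also the number of nerves of simple $d$-polytopes with $n$ labeled facets.

The prism $Q\times[0,1]$ over a simple polytope $Q$ is simple and has two more facets. If these get the last two labels, then the nerve of the prism restricts to that of $Q$. Therefore
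\begin{equation}\label{eq:prism}
p(d+1,n+2)\ge p(d,n).
\end{equation}

From now on $k\ge2$ is a fixed integer. An \defn{ellipsoid} always means a solid ellipsoid in $\RR^k$ with axes parallel to the coordinate axes. That is, it is a set $\{x\in\RR^k \mid g(x)\le0\}$ with nonempty interior, where
\begin{equation}\label{eq:quadric}
g(x)=b_0+\sum_{j=1}^k (a_jx_j^2+b_jx_j),\qquad a_1,\dots,a_k>0.
\end{equation}

\begin{definition}
Let $T\subset\RR$ be a finite set with at least three elements. An \defn{$N$-pattern} in the grid $T^k$ is a sequence of nonempty sets of the form
\[
(E_1\cap T^k,\ \dots,\ E_N\cap T^k),
\]
where $E_1,\dots,E_N$ are pairwise disjoint ellipsoids contained in the open cube $(\min T,\max T)^k$.
\end{definition}

\section{Many patterns}\label{sec:patterns}

To get many patterns, we divide an integer grid into blocks and put at most one ellipsoid in each block, as in Figure~\ref{fig:pattern}.

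\begin{lemma}\label{lem:patterns}
Let $q,s,N$ be positive integers with $N\le q^k$, and let $T=\{0,1,\dots,3qs+1\}$. Then the number of $N$-patterns in $T^k$ is at least $N!\,s^{2kN}$.
\end{lemma}

\begin{proof}
Consider the $s^{2k}$ ellipsoids with center $c\in\{s+1,\dots,2s\}^k$ and semi-axes $r_1,\dots,r_k\in[s]$. They all lie in $[1,3s]^k$. Among the integer points of such an ellipsoid, the extreme values of the $j$th coordinate are $c_j-r_j$ and $c_j+r_j$. So these ellipsoids have distinct nonempty sets of integer points.

The translates of $[1,3s]^k$ by the vectors in $\{0,3s,\dots,3(q-1)s\}^k$ are $q^k$ disjoint blocks inside $(0,3qs+1)^k$. Fix $N$ of them and order them in any of the $N!$ ways. Let $E_i$ be any of the ellipsoids above, translated to the $i$th block. Different choices give different patterns.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.36]
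\foreach \a in {0,6}{\foreach \b in {0,6}{
  \fill[black!8] (\a+1,\b+1) rectangle (\a+6,\b+6);}}
\draw (0,0) rectangle (13,13);
\filldraw[fill=blue!20,draw=blue,thick] (3,4) ellipse (2 and 1);
\filldraw[fill=blue!20,draw=blue,thick] (10,3) ellipse (1 and 2);
\filldraw[fill=blue!20,draw=blue,thick] (4,10) ellipse (2 and 2);
\filldraw[fill=blue!20,draw=blue,thick] (9,9) ellipse (1 and 1);
\foreach \a in {0,...,13}{\foreach \b in {0,...,13}{
  \fill (\a,\b) circle (0.08);}}
\end{tikzpicture}
\caption{Ellipsoids as in Lemma~\ref{lem:patterns}, for $k=q=s=2$ and $N=4$. In the next section the dots become the vertices of a product of two $14$-gons, and each ellipse becomes a new facet.}
\label{fig:pattern}
\end{figure}

\section{Many polytopes}\label{sec:polytopes}

\subsection{Cutting a product of polygons}

The next lemma contains all the geometry in the proof.

\begin{lemma}\label{lem:cut}
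Let $T\subset\RR$ have $m\ge3$ elements. Then $p(2k,\,km+N)$ is at least the number of $N$-patterns in $T^k$.
\end{lemma}

\begin{proof}
Let $C$ be the $m$-gon $\conv\{(t,t^2)\mid t\in T\}$, and let
\[
P=\{(x,y)\in\RR^k\times\RR^k \mid (x_j,y_j)\in C \text{ for all } j\in[k]\}
\]
be the product of $k$ copies of $C$. This is a simple $2k$-polytope with $km$ facets, which we label by $[km]$ once and for all. Its vertices are the points $(x,y)$ with $x\in T^k$ and $y_j=x_j^2$ for all $j$. By convexity, $y_j\ge x_j^2$ everywhere on $P$. Call a vertex \emph{outer} if $x_j=\min T$ for some $j$. Every facet of $P$ has an outer vertex, because it restricts only one of the $k\ge2$ factors.

Given a pattern, choose ellipsoids $E_i=\{g_i\le0\}$ that produce it, with $g_i$ as in~\eqref{eq:quadric}. We may assume that no $g_i$ vanishes at a point of $T^k$. Indeed, subtracting a small positive constant from each $g_i$ achieves this without changing the pattern, and by compactness the ellipsoids remain disjoint and inside the open cube.

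Let $f_i(x,y)$ be the affine function obtained from $g_i(x)$ by replacing each $x_j^2$ with $y_j$. The coefficients of the squares are positive, so
\begin{equation}\label{eq:key}
f_i(x,y)\ge g_i(x)\quad\text{on $P$, with equality at the vertices of $P$.}
\end{equation}
In particular, $f_i$ is positive at the outer vertices, and the hyperplane $H_i=\{f_i=0\}$ contains no vertex of $P$. Define
\[
Q=P\cap\{f_1\ge0\}\cap\dots\cap\{f_N\ge0\}.
\]
The lemma follows from four observations.

\begin{enumerate}
\item[(a)] \emph{The caps $P\cap\{f_i\le0\}$ are pairwise disjoint, and so $Q\cap H_i=P\cap H_i$.}
By~\eqref{eq:key}, every point $(x,y)$ of the $i$th cap has $x\in E_i$.

\item[(b)] \emph{$Q$ is a $2k$-polytope with $km+N$ facets.}
Near an outer vertex, $Q$ coincides with $P$. So $Q$ is full-dimensional, and each facet $F$ of $P$ gives a facet $F\cap Q$ of $Q$, which keeps its label. Since $E_i$ contains a grid point, $f_i$ takes both signs on $P$. Hence $H_i$ meets the interior of $P$, and by~(a) the sets $P\cap H_i$ are $N$ further facets of $Q$. We give $P\cap H_i$ the label $km+i$. This accounts for all the inequalities that define $Q$.

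\item[(c)] \emph{$Q$ is simple.}
By~(a), a vertex of $Q$ is either a vertex of $P$ or a point where exactly one $H_i$ crosses the relative interior of an edge of $P$. In both cases it lies in exactly $2k$ facets.

\item[(d)] \emph{The nerve of $Q$ determines the pattern.}
Let $e$ be an edge of $P$, and let $I\subset[km]$ be the set of labels of the facets containing it. By~(a), the facets of $Q$ with labels in $I\cup\{km+i\}$ intersect in $e\cap H_i$. So the nerve tells us along which edges of $P$ the function $f_i$ changes sign. The graph of $P$ is connected and $f_i$ is positive at the outer vertices, so this gives the sign of $f_i$ at every vertex. By~\eqref{eq:key}, the negative vertices are exactly those with $x\in E_i\cap T^k$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Counting the polytopes}

It remains to choose the size of the grid.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
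Let $k=\floor{d/2}\ge2$. For large $n$, put
\begin{equation}\label{eq:parameters}
q=\lceil n^{1/k}\rceil,\qquad s=\left\lfloor \frac{n^{1-1/k}}{\log n}\right\rfloor,
\end{equation}
and let $m=3qs+2$ and $N=n-km$. Then $m=O(n/\log n)$, so $N=(1-o(1))n$, and also $N\le n\le q^k$. Lemmas~\ref{lem:patterns} and~\ref{lem:cut} give
\[
\log p(2k,n)\ \ge\ \log N!+2kN\log s\ =\ \Bigl(1+2k\bigl(1-\tfrac1k\bigr)-o(1)\Bigr)\,n\log n .
\]
Since $\log n!\sim n\log n$, this says that $p(2k,n)\ge(n!)^{2k-1-o(1)}$. By~\eqref{eq:prism} we have $p(2k+1,n)\ge p(2k,n-2)$, so the same bound holds in dimension $2k+1$.
\end{proof}

\begin{remark}
The longer argument in~\cite{PPS} has two by-products that ours does not have: its polytopes are $\floor{(d-1)/2}$-neighborly, and it finds many regular triangulations of certain cyclic polytopes. The polars of our polytopes are far from neighborly, since by~(a) their last $N$ vertices are pairwise non-adjacent.
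\end{remark}

\section{Even more polytopes}\label{sec:more}

In Lemma~\ref{lem:patterns}, each of the $2k$ parameters of an ellipsoid takes $s$ values. With an unevenly spaced grid of comparable size, each can take $s^k$ values. We place $2k$ tiny copies of $[s]^k$ next to the unit sphere, and deform the sphere so that it encloses a prescribed number of points of each copy.

\begin{lemma}\label{lem:clusters}
For every positive integer $s$ there is a set $S\subset(-2,2)$ with $|S|\le2k^2s$ such that there are at least $s^{2k^2}$ distinct nonempty sets $E\cap S^k$, with $E$ an ellipsoid contained in $(-2,2)^k$.
\end{lemma}

\begin{proof}
Let $V$ be the $2k$-dimensional space of polynomials spanned by $x_1,\dots,x_k,x_1^2,\dots,x_k^2$. Evaluation at the $2k$ points $\pm e_1,\dots,\pm e_k$ is an isomorphism $V\to\RR^{2k}$, and this remains true if the points are moved slightly. Move them to unit vectors $u_1,\dots,u_{2k}$ such that each function $z\mapsto\langle u_i,z\rangle$ is injective on $[s]^k$. This only requires avoiding finitely many hyperplanes through the origin. Fix $\delta>0$ smaller than all the numbers $|\langle u_i,z-z'\rangle|$ with $i\in[2k]$ and $z\ne z'$ in $[s]^k$.

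For each of the $s^{2k^2}$ sequences $(z_1,\dots,z_{2k})$ of points of $[s]^k$, let $h\in V$ be the polynomial with $h(u_i)=\langle u_i,z_i\rangle+\delta$ for all $i$, and put
\[
g(x)=\|x\|^2-1-2\varepsilon h(x).
\]
For $z\in[s]^k$ we have, as $\varepsilon\to0$,
\[
g(u_i+\varepsilon z)=2\varepsilon\bigl(\langle u_i,z-z_i\rangle-\delta\bigr)+O(\varepsilon^2),
\]
and the coefficient of $\varepsilon$ is nonzero by the choice of $\delta$. There are finitely many sequences, so we can fix one small $\varepsilon>0$ such that the following holds for all of them: $E=\{g\le0\}$ is an ellipsoid, both $E$ and the points $u_i+\varepsilon z$ lie in $(-2,2)^k$, and
\[
u_i+\varepsilon z\in E\quad\Longleftrightarrow\quad\langle u_i,z\rangle\le\langle u_i,z_i\rangle
\qquad\text{for all } i\in[2k],\ z\in[s]^k.
\]

Let $S$ be the set of all coordinates of the points $u_i+\varepsilon z$. Then $|S|\le 2k\cdot k\cdot s$, and $S^k$ contains all these points. The set $E\cap S^k$ is nonempty and determines each $z_i$, as the unique maximizer of $\langle u_i,z\rangle$ among those $z\in[s]^k$ with $u_i+\varepsilon z\in E$.
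\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:more}]
Take $q$ and $s$ as in~\eqref{eq:parameters} and $S$ as in Lemma~\ref{lem:clusters}. Let
\[
T=\{-2,\ 4q-2\}\cup\bigcup_{a=0}^{q-1}(S+4a),\qquad m=|T|,\qquad N=n-km.
\]
Again $m=O(n/\log n)$ and $N\le q^k$. The translates of $(-2,2)^k$ by the vectors in $\{0,4,\dots,4(q-1)\}^k$ are $q^k$ disjoint blocks inside $(\min T,\max T)^k$, and each of them meets $T^k$ in the corresponding translate of $S^k$. Ordering $N$ of the blocks and choosing an ellipsoid in each gives at least $N!\,s^{2k^2N}$ different $N$-patterns. By Lemma~\ref{lem:cut},
\[
\log p(2k,n)\ \ge\ \log N!+2k^2N\log s\ =\ \bigl(1+2k(k-1)-o(1)\bigr)\,n\log n .
\]
As before, \eqref{eq:prism} extends the bound to dimension $2k+1$.
\end{proof}

\begin{remark}
An unlabeled type has at most $n!$ labelings, and $2k(k-1)\ge2k\ge d-1$. So Theorem~\ref{thm:more} gives at least $(n!)^{d-1-o(1)}$ types even without labels, for every $d>3$.
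\end{remark}

\end{document}
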